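\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{times}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Spec{\operatorname{Spec}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Ker{\operatorname{Ker}}
\newcommand\Coker{\operatorname{Coker}}
\newcommand\Isom{\operatorname{Isom}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\id{\operatorname{id}}
\newcommand\Lotimes{\otimes^{\mathrm L}}

\begin{document}

\title[Algebraization of formal points]
{On the algebraization of formal points and affine stabilizers}
\author{Claude}
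\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ denote a quasi-separated algebraic stack. We prove that
$X(A) \to \varprojlim X(A/I^n)$ is an equivalence for every
$I$-adically complete ring $A$ if and only if the stabilizers of $X$
are affine. There is no finiteness condition on $A$ or $I$, and the
diagonal of $X$ need not be separated. This closes the gap between
the algebraization theorems of Bhatt, of Bhatt and Halpern-Leistner,
and of Hall and Rydh.

The main tool is a Noetherian formal chart through a given affine
point. It also yields smooth affine charts, and thereby the same
statement for inverse systems with henselian kernels.
\end{abstract}

\maketitle

\section{Introduction}

Let $I$ denote an ideal of a commutative ring $A$ such that
$A = \varprojlim A/I^n$. For an algebraic stack $X$ restriction
defines a functor of groupoids
\[
\rho : X(A) \longrightarrow \varprojlim X(A/I^n).
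\]
The objects on the right are called formal points of $X$. The
algebraization problem asks for which stacks $\rho$ is an equivalence
for all $(A,I)$. For an affine scheme $X$ this is clear. In general
the formal point does not lie in a given affine chart, and a covering
of $\Spec A/I$ does not induce a covering of $\Spec A$ by completed
pieces. Non-Noetherian rings cannot be avoided here. For instance, the
case $A = R[[t]]$, with $R$ arbitrary, identifies the functor of arcs
on $X$ with the limit of the functors of jets.

Bhatt proved that $\rho$ is an equivalence for quasi-compact and
quasi-separated algebraic spaces, and he observed that this fails for
some stacks (cf. \cite{B}). Bhatt and Halpern-Leistner extended his
theorem to stacks with quasi-affine diagonal that are Noetherian or
have a compactly generated derived category (cf. \cite{BHL}). By
Rydh's approximation theorem (cf. \cite{Ry}) the last two conditions
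may be dropped. Hall and Rydh treated Noetherian stacks which merely
have affine stabilizers, but in this generality they require that $A$
is Noetherian and that $A/I$ is a G-ring (cf.
\cite[Corollary 1.5]{HR}).

So the known results restrict either the diagonal or the ring. They
leave the case of affine stabilizers open, even for Noetherian rings
$A$. We remove both restrictions and obtain the following answer.

\begin{theorem} \label{1.1}
For a quasi-separated algebraic stack $X$ the following conditions are
equivalent:
\begin{itemize}
\item[(i)] $X$ has affine stabilizers.
\item[(ii)] $X(A) \to \varprojlim X(A/I^n)$ is an equivalence for
every ring $A$ and every ideal $I$ with $A = \varprojlim A/I^n$.
\item[(iii)] This functor is essentially surjective whenever $A$ is a
two-dimensional regular Noetherian domain, complete with respect to a
principal ideal $I$.
\end{itemize}
\end{theorem}

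The earlier theorems rest on versions of Tannaka duality over the ring
$A$. We do not prove a new duality. Instead we show that all the formal
points extending a given point are induced from a single Noetherian
one, to which the theorem of Hall and Rydh applies.

\begin{theorem} \label{1.2}
Let $X$ be of finite presentation over $\mathbb Z$ with affine
stabilizers. Let $x_0 \in X(S_0)$ for a finitely generated ring $S_0$.
Then there are a Noetherian $J$-adically complete ring $S$ with
$S/J = S_0$ and a point $\xi \in X(S)$ extending $x_0$ such that
$\xi$ is formally smooth for the $J$-adic topology
(cf. Definition \ref{2.1}).
\end{theorem}

The morphism $x_0$ is arbitrary here, and $X$ may be singular.
Together with Artin algebraization for pairs this gives Theorem
\ref{1.1} a geometric explanation and a wider range.

\begin{theorem} \label{1.3}
Let $X$ denote a quasi-separated algebraic stack with affine
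stabilizers.
\begin{itemize}
\item[(a)] Every morphism from an affine scheme to $X$ factors through
a smooth morphism $W \to X$ with $W$ an affine scheme.
\item[(b)] Let $A_0 \leftarrow A_1 \leftarrow \cdots$ be surjective
ring homomorphisms whose kernels define henselian pairs. Then
$X(\varprojlim A_n) \to \varprojlim X(A_n)$ is an equivalence.
\end{itemize}
\end{theorem}

The construction of $S$ is a variant of Schlessinger's hull (cf.
\cite{S}) over a base that is not a field. The method of thickening an
affine scheme over $X$ order by order and then algebraizing the result
is due to Alper, Hall and Rydh (cf. \cite{AHR}), and it is developed
further in \cite{AHHR}. There it is applied to morphisms that are
smooth or syntomic over a closed substack of $X$. Our proof of the
necessity of (i) adapts the classical torsors of infinite order under
abelian varieties (cf. \cite[Chapter XIII]{Ra}), which also underlie
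the counterexamples in \cite{B} and \cite{HR}.

Section 2 collects the notation and the results that we quote. In
Section 3 we construct the formal charts. Section 4 contains the
positive results on algebraization. In Section 5 we show that neither
the condition on the stabilizers nor quasi-separatedness can be
omitted.

\section{Preliminary Results}

\subsection{Notation}
Rings are commutative and not necessarily Noetherian. Algebraic spaces
and stacks are understood as in \cite{St}. A stack $X$ is
quasi-separated if its diagonal is quasi-compact and quasi-separated.
Then $\Isom(x,y)$ is a quasi-separated algebraic space of finite type
over $A$ for all $x,y \in X(A)$. We say that $X$ has affine
stabilizers if $\Aut(x)$ is affine for every field $k$ and every
$x \in X(k)$. Stacks of finite presentation over $\mathbb Z$ are
quasi-compact and quasi-separated by definition.

An \emph{$X$-ring} is a ring $R$ together with a point $x \in X(R)$.
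An \emph{$X$-homomorphism} $(R,x) \to (R',x')$ is a ring homomorphism
together with an isomorphism $x_{R'} \simeq x'$. The resulting
category is opposite to that of affine schemes over $X$. Diagrams of
$X$-rings are always meant to commute in this category. An
$X$-homomorphism is an isomorphism as soon as it is bijective. A
quotient of an $X$-ring is an $X$-ring.

A \emph{tower} is an inverse system $\{A_n\}_{n \geq 0}$ of rings with
surjective transition maps. A formal point of $X$ on it is the same as
a structure of an inverse system of $X$-rings. The formal point is
\emph{algebraizable} if it lies in the essential image of
$X(\varprojlim A_n)$.

\begin{definition} \label{2.1}
Let $J$ be an ideal of an $X$-ring $S$. A homomorphism $S \to C$ is
called \emph{continuous} if it annihilates a power of $J$. We call $S$
\emph{formally smooth} if, for every surjective $X$-homomorphism
$B \to C$ with nilpotent kernel, every continuous $X$-homomorphism
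$S \to C$ lifts to a continuous $X$-homomorphism $S \to B$.
\end{definition}

It is important that $B$ and $C$ are arbitrary rings in this
definition.

\subsection{Square-zero extensions}
Let $B \to C$ be a surjective $X$-homomorphism with nilpotent kernel,
and let $R \to C$ be an $X$-homomorphism. Then
\begin{equation} \label{eq:fibre}
X(B \times_C R) \simeq X(B) \times_{X(C)} X(R)
\end{equation}
(cf. \cite[Tag 07WN]{St}). So $B \times_C R$ is an $X$-ring, and the
two projections form a commutative square of $X$-rings over $C$.

An \emph{$X$-extension} of $R$ by an $R$-module $M$ is a surjective
$X$-homomorphism $R' \to R$ whose kernel has square zero and is
identified with $M$. Let $L_R$ denote the cotangent complex of the
representable morphism $\Spec R \to X$. We need the following standard
facts (cf. \cite[Theorem 1.1]{O1} and \cite[Section 8]{O2}).

\begin{proposition} \label{2.2}
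Let $R$ denote an $X$-ring.
\begin{itemize}
\item[(a)] $H^i(L_R) = 0$ for $i > 0$. If $X$ and $R$ are of finite
presentation over $\mathbb Z$, all $H^i(L_R)$ are finitely generated.
\item[(b)] An $X$-extension $R'$ of $R$ by $M$ gives a distinguished
triangle
\[
L_{R'} \Lotimes_{R'} R \longrightarrow L_R \longrightarrow L_{R/R'}
\longrightarrow ,
\]
where $\tau_{\geq -1} L_{R/R'} \simeq M[1]$.
\item[(c)] The induced morphism $L_R \to M[1]$ is called the class of
$R'$. It defines a bijection between isomorphism classes of
$X$-extensions and $\Ext^1_R(L_R,M)$, functorial in $M$.
\end{itemize}
\end{proposition}

Let $R'$ and $R''$ be $X$-extensions of $R$ by $M'$ and $M''$ with
classes $c'$ and $c''$. By (c) a linear map $u : M' \to M''$ is
induced by an $X$-homomorphism $R' \to R''$ over $R$ if and only if
$u_*c' = c''$. An extension has a section in the category of $X$-rings
if and only if its class is zero.

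\subsection{Noetherian algebraization and approximation}
We quote three theorems. The last one is needed only for Theorem
\ref{1.3}.

\begin{theorem}[{\cite[Corollary 1.5]{HR}}] \label{2.3}
Let $X$ be a Noetherian algebraic stack with affine stabilizers. Let
$S$ be a Noetherian $J$-adically complete ring such that $S/J$ is a
G-ring. Then $X(S) \to \varprojlim X(S/J^n)$ is an equivalence.
\end{theorem}

\begin{theorem}[\cite{Ry}] \label{2.4}
A quasi-compact and quasi-separated algebraic stack admits an affine
morphism to an algebraic stack of finite presentation over
$\mathbb Z$.
\end{theorem}

\begin{theorem}[Artin algebraization for pairs, \cite{AHHR}]
\label{2.5}
Let $X$ be an algebraic stack of finite presentation over $\mathbb Z$.
Let $S$ be a Noetherian, $J$-adically complete and formally smooth
$X$-ring such that $S/J$ is a finitely generated ring. Then there are
a finitely generated $X$-ring $R$, an ideal $\mathfrak a \subseteq R$,
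and for every $n \geq 1$ an isomorphism of $X$-rings
$R/\mathfrak a^n \simeq S/J^n$ carrying $\mathfrak a/\mathfrak a^n$
onto $J/J^n$.
\end{theorem}

The approximation in \ref{2.4} can be chosen to preserve affine
stabilizers. This is due to Hall and Rydh (cf. \cite{HR1}). We give
the short argument.

\begin{lemma} \label{2.6}
Let $X$ be quasi-compact and quasi-separated with affine stabilizers.
Then there is an affine morphism $X \to Y$, where $Y$ is of finite
presentation over $\mathbb Z$ and has affine stabilizers.
\end{lemma}

\begin{proof}
Choose $X \to X_0$ as in \ref{2.4}. A quasi-coherent algebra on the
Noetherian stack $X_0$ is the filtered union of its subalgebras of
finite type. So $X = \varprojlim X_\lambda$ with $X_\lambda$ affine
and of finite type over $X_0$. Choose a smooth surjection
$V_0 \to X_0$ from an affine scheme. Let $V_\lambda$ and
$V = \varprojlim V_\lambda$ be its base changes.

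Let $E_\lambda \subseteq V_\lambda$ be the set of points whose
stabilizer in $X_\lambda$ is not affine. If the stabilizer at a point
is affine, the same holds on a dense open subset of the closure of
that point. Hence $E_\lambda$ is closed, and so compact, in the
constructible topology.

An affine morphism induces closed immersions of stabilizers. Therefore
the $E_\lambda$ form an inverse system. For $v \in V$ the stabilizers
in the $X_\lambda$ form a decreasing family of closed subgroups of a
group of finite type over $k(v)$. This family is eventually equal to
the stabilizer in $X$, which is affine. Thus
$\varprojlim E_\lambda = \emptyset$. By compactness some $E_\lambda$
is empty. Put $Y = X_\lambda$.
\end{proof}

\section{On the construction of formal charts}

In this section $X$ denotes an algebraic stack of finite presentation
over $\mathbb Z$, and $S_0$ a finitely generated $X$-ring. The
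stabilizers play no role until the last subsection.

\subsection{The first neighbourhood}
By \ref{2.2} (a) we may represent $\tau_{\geq -1}L_{S_0}$ by a complex
$d : N \to P$ in degrees $-1, 0$, where both modules are finitely
generated and $P$ is free. For an $S_0$-module $M$ it follows that
\begin{equation} \label{eq:ext}
\Ext^1_{S_0}(L_{S_0},M) \simeq
\Coker \big( \Hom(P,M) \to \Hom(N,M) \big).
\end{equation}
Let $S_1$ denote the $X$-extension of $S_0$ by $N$ whose class is
represented by $\id_N$.

\begin{lemma} \label{3.1}
The $X$-ring $S_1$ has the following properties:
\begin{itemize}
\item[(a)] $H^0(L_{S_1} \Lotimes S_0) \simeq P$.
\item[(b)] For every $X$-extension $S'$ of $S_0$ there is an
$X$-homomorphism $S_1 \to S'$ over $S_0$.
\item[(c)] Let $\pi : S' \to S_1$ be a surjective $X$-homomorphism
such that $J' = \Ker(S' \to S_0)$ has square zero. Then $\pi$ has a
section in the category of $X$-rings.
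\end{itemize}
\end{lemma}

\begin{proof}
Truncation maps the triangle of \ref{2.2} (b) for $S_1 \to S_0$ to the
triangle $P \to \tau_{\geq -1}L_{S_0} \to N[1] \to$. On the second and
third terms this map is bijective on $H^{-1}$ and $H^0$. So (a)
follows by the five lemma. By \eqref{eq:ext} every class is the
push-forward of the class of $S_1$, which proves (b).

In (c) the ring $S'$ is an $X$-extension of $S_0$ by $J'$. Represent
its class by $\psi : N \to J'$. Its push-forward along $\pi$ is the
class of $S_1$. That is, $\pi\psi = \id_N + hd$ for some
$h : P \to N$. Since $P$ is free, $h$ lifts to $h' : P \to J'$.
Replacing $\psi$ by $\psi - h'd$ we may assume that $\pi\psi = \id_N$.

Let $\sigma : S_1 \to S'$ be an $X$-homomorphism over $S_0$ that
induces $\psi$. Then $\pi\sigma$ induces the identity on $N$ and on
$S_0$. Hence it is an automorphism of the $X$-ring $S_1$, and
$\sigma(\pi\sigma)^{-1}$ is a section of $\pi$.
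\end{proof}

\subsection{The higher neighbourhoods}
Let $S_{k+1} \to S_k \to S_0$ be surjective $X$-homomorphisms, and put
$J_k = \Ker(S_k \to S_0)$. We call $S_{k+1} \to S_k$ \emph{versal} if
every $X$-extension of $S_k$ by an $S_0$-module receives an
$X$-homomorphism from $S_{k+1}$ over $S_k$. For example,
$S_1 \to S_0$ is versal by \ref{3.1} (b).

\begin{lemma} \label{3.2}
Let $S_{k+1} \to S_k$ be versal. Let $B$ be an $X$-extension of an
$X$-ring $C$ by $K$, and let $\phi : S_k \to C$ be an $X$-homomorphism
with $\phi(J_k)K = 0$. Then the composite $S_{k+1} \to S_k \to C$
lifts to an $X$-homomorphism $S_{k+1} \to B$.
\end{lemma}

\begin{proof}
By \eqref{eq:fibre} the ring $B \times_C S_k$ is an $X$-extension of
$S_k$ by $K$, and $K$ is an $S_0$-module. So there is an
$X$-homomorphism $S_{k+1} \to B \times_C S_k$ over $S_k$. Compose it
with the first projection.
\end{proof}

Versal extensions are easy to produce. The point of the next result is
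that they can be chosen to form an adic system.

\begin{proposition} \label{3.3}
The extension $S_1 \to S_0$ is the beginning of a tower $\{S_n\}$ of
finitely generated $X$-rings such that for all $n \geq 1$:
\begin{itemize}
\item[(a)] $S_n \to S_{n-1}$ is versal,
\item[(b)] $H^0(L_{S_n} \Lotimes S_0) \simeq P$,
\item[(c)] $\Ker(S_n \to S_{n-1}) = J_n^n$ and $J_n^{n+1} = 0$.
\end{itemize}
\end{proposition}

\begin{proof}
The case $n = 1$ follows from \ref{3.1}. Suppose that
$S_1, \ldots, S_n$ are constructed. Put $L = L_{S_n} \Lotimes S_0$ and
$N_n = H^{-1}(L)$. This is a finitely generated $S_0$-module. Since
$H^0(L)$ is free, passing to $H^{-1}$ gives an isomorphism
\begin{equation} \label{eq:rep}
\Ext^1_{S_n}(L_{S_n},M) = \Ext^1_{S_0}(L,M) \simeq \Hom_{S_0}(N_n,M)
\end{equation}
for every $S_0$-module $M$. Define $S_{n+1}$ as the $X$-extension of
$S_n$ by $N_n$ that corresponds to the identity. It is a finitely
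generated ring, and it satisfies (a) by \eqref{eq:rep}.

Tensoring the triangle of \ref{2.2} (b) with $S_0$ provides an exact
sequence
\[
H^{-1}(L) \to N_n \to H^0(L_{S_{n+1}} \Lotimes S_0) \to H^0(L) \to 0.
\]
The first map is the identity by construction. This proves (b).

For (c) write $J = J_{n+1}$. We have $J^{n+1} \subseteq N_n$ and
$JN_n = 0$, so that $J^{n+2} = 0$. It remains to show that
$M = N_n/J^{n+1}$ vanishes. The ring $S' = S_{n+1}/J^{n+1}$ is an
$X$-extension $\pi : S' \to S_n$ by $M$. Under \eqref{eq:rep} its
class is the canonical surjection $N_n \to M$. So it is enough to find
a section of $\pi$ in the category of $X$-rings.

Put $J' = JS'$. By the inductive hypothesis $S_n/J_n^2 = S_1$. Hence
$\pi$ induces a surjection $S'/J'^2 \to S_1$, which has a section
$\sigma_1$ by \ref{3.1} (c). Applying \ref{3.2} for
$k = 1, \ldots, n-1$ we lift it successively to $X$-homomorphisms
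\[
\sigma_k : S_k \longrightarrow S'/J'^{k+1}, \quad k = 1, \ldots, n.
\]
The lemma applies because $\sigma_k$ maps $J_k$ into the image of
$J'$, which annihilates $J'^{k+1}/J'^{k+2}$.

As $J'^{n+1} = 0$, the last map is $\sigma_n : S_n \to S'$. The
endomorphism $\pi\sigma_n$ of $S_n$ is the identity modulo $J_n^2$. So
it preserves the finite $J_n$-adic filtration and induces the identity
on the associated graded ring. Therefore it is an automorphism, and
$\sigma_n(\pi\sigma_n)^{-1}$ is the required section.
\end{proof}

\subsection{Passing to the limit}
Now the condition on the stabilizers comes in.

\begin{proof}[Proof of Theorem \ref{1.2}]
Take the tower of \ref{3.3}, and put $S = \varprojlim S_n$ and
$J = \Ker(S \to S_0)$. By \ref{3.3} (c) we have
$S_n/J_n^{k+1} = S_k$ for $k \leq n$, and $J_1 = N$ is finitely
generated. It follows that $S$ is Noetherian and $J$-adically complete
with $S/J^{n+1} = S_n$ (cf. \cite[Chapter 0, 7.2.7 and 7.2.8]{EGA}).
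The finitely generated ring $S_0$ is a G-ring. By \ref{2.3} there is a
point $\xi \in X(S)$ that induces the given tower of $X$-rings.

Let $B \to C$ be a surjective $X$-homomorphism with nilpotent kernel
$K$, and let $S \to C$ be a continuous $X$-homomorphism. We have to
lift it. Filtering by the powers of $K$ we may assume that $K^2 = 0$.
The given map factors through some $S_m$. Then
\[
K \supseteq J_mK \supseteq \cdots \supseteq J_m^{m+1}K = 0
\]
is a chain of $C$-submodules of $K$, hence of ideals of $B$. Its
successive quotients are annihilated by $J_m$. So $m+1$ applications
of \ref{3.2} give a lift $S \to S_{2m+1} \to B$.
\end{proof}

\section{Algebraization results}

\subsection{Towers with nilpotent kernels}
First we observe that only essential surjectivity has to be proved.

\begin{lemma} \label{4.1}
Let $\{A_n\}$ be a tower with limit $A$. Suppose that the formal points
on $\{A_n\}$ of every quasi-separated algebraic space are
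algebraizable. Then $X(A) \to \varprojlim X(A_n)$ is fully faithful
for every quasi-separated algebraic stack $X$.
\end{lemma}

\begin{proof}
Let $Z$ be a quasi-separated algebraic space over $A$ with compatible
sections over the $A_n$. They are induced by a morphism
$z : \Spec A \to Z$. The composite $\Spec A \to Z \to \Spec A$
corresponds to an endomorphism of $A$ that commutes with all the
projections $A \to A_n$. This is the identity, so $z$ is a section.

For $x,y \in X(A)$ apply this remark to $Z = \Isom(x,y)$. It shows
that the functor is full. Next let $\alpha, \beta$ be two sections of
$\Isom(x,y)$ that agree over every $A_n$. Their equalizer is an
algebraic space with a monomorphism to $\Spec A$, so it is separated.
By the remark it has a section. Hence $\alpha = \beta$.
\end{proof}

\begin{theorem} \label{4.2}
Let $X$ denote a quasi-separated algebraic stack with affine
stabilizers. Let $\{A_n\}$ be a tower whose transition maps have
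nilpotent kernels, and put $A = \varprojlim A_n$. Then
$X(A) \to \varprojlim X(A_n)$ is an equivalence.
\end{theorem}

\begin{proof}
Algebraic spaces have trivial stabilizers. So by \ref{4.1} it suffices
to show that a formal point $(x_n)$ of any such $X$ is algebraizable.

First let $X$ be of finite presentation over $\mathbb Z$. Then there
are a finitely generated $X$-ring $S_0$ and an $X$-homomorphism
$S_0 \to A_0$. Choose $(S,\xi)$ as in Theorem \ref{1.2}. By formal
smoothness the map $S \to S_0 \to A_0$ lifts successively to
continuous $X$-homomorphisms $S \to A_n$. They define a homomorphism
$S \to A$ together with compatible isomorphisms $\xi_{A_n} \simeq x_n$.
Thus $\xi_A$ algebraizes $(x_n)$.

In general all the $\Spec A_n$ have the same quasi-compact underlying
space. So we may replace $X$ by a quasi-compact open substack. Choose
an affine morphism $X \to Y$ as in \ref{2.6}. By the first case the
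image of $(x_n)$ in $Y$ is algebraized by some $y \in Y(A)$. Write
\[
X \times_{Y,y} \Spec A = \Spec D.
\]
The $x_n$ define compatible $A$-algebra homomorphisms $D \to A_n$.
Their limit $D \to A$ gives a point of $X(A)$ that algebraizes
$(x_n)$.
\end{proof}

With $A_n = A/I^{n+1}$ this is the implication (i) $\Rightarrow$ (ii)
of Theorem \ref{1.1}. We record two particular cases.

\begin{corollary} \label{4.3}
\begin{itemize}
\item[(a)] For $X$ as in \ref{4.2} and any ring $R$ there is an
equivalence $X(R[[t]]) \simeq \varprojlim X(R[t]/(t^n))$.
\item[(b)] Let $A$ be $I$-adically complete. Let $G$ be a flat group
algebraic space of finite presentation over $A$ with affine fibres.
Then $G$-torsors over $A$ are equivalent to compatible systems of
$G$-torsors over the rings $A/I^n$.
\end{itemize}
\end{corollary}

\begin{proof}
Part (a) is immediate. For (b) apply \ref{4.2} to $BG$ and to
$\Spec A$, and take the fibre over the identity of $\Spec A$.
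\end{proof}

\begin{example} \label{4.4}
Let $k$ be a field of characteristic different from $2$. The union $H$
of $\{1\} \times \mathbb A^1$ and
$\{-1\} \times (\mathbb A^1 \setminus \{0\})$ is an \'etale central
subgroup of $\mathrm{GL}_n \times \mathbb A^1$ over $\mathbb A^1$. The
quotient $G$ is smooth with affine fibres. It is not separated, since
$H$ is not closed. So \ref{4.2} applies to $BG$, although this is
neither a Deligne-Mumford stack nor a stack with quasi-affine
diagonal.
\end{example}

\subsection{Smooth charts and henselian kernels}
In order to pass from nilpotent to henselian kernels we replace the
formal chart by one of finite type.

\begin{proof}[Proof of Theorem \ref{1.3}]
For (a) we may assume that $X$ is quasi-compact. Let $X \to Y$ be as
in \ref{2.6}. If the composite morphism to $Y$ factors through a
smooth affine chart $W' \to Y$, then $W' \times_Y X$ has the required
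properties. So we may assume that $X$ is of finite presentation over
$\mathbb Z$. Then it is enough to consider a finitely generated
$X$-ring $S_0$.

Choose $S$ as in Theorem \ref{1.2} and $(R,\mathfrak a)$ as in
\ref{2.5}. We claim that $\Spec R \to X$ is smooth along
$V(\mathfrak a)$. Let $B \to C$ be a surjection of Artinian local
$X$-rings, and let $R \to C$ be an $X$-homomorphism that maps
$\mathfrak a$ into the maximal ideal. Choose $n$ with
$\mathfrak m_B^n = 0$. The map factors through
$R/\mathfrak a^n \simeq S/J^n$, and the induced map $S \to C$ lifts to
$B$. The lift sends $J$ into $\mathfrak m_B$, so it annihilates $J^n$.
Hence it defines a lift $R \to B$. The claim follows by the
infinitesimal criterion for smoothness.

The non-smooth locus is closed and disjoint from $V(\mathfrak a)$. So
it is contained in $V(f)$ for some $f \in 1 + \mathfrak a$. Then
$W = \Spec R_f$ is smooth over $X$ and contains
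$\Spec R/\mathfrak a \simeq \Spec S_0$. This proves (a).

For (b) it suffices again to algebraize a formal point $(x_n)$ (cf.
\ref{4.1}). By (a) the point $x_0$ lifts to $w_0 \in W(A_0)$ for a
smooth affine chart $W \to X$. Suppose that a lift $w_n \in W(A_n)$ of
$x_n$ is given. The fibre product $Z = W \times_X \Spec A_{n+1}$ is a
smooth quasi-separated algebraic space over $A_{n+1}$, and $w_n$
defines a section of $Z$ over $A_n$.

By (a), applied to $Z$, this section factors through an affine scheme
$Z'$ that is smooth over $Z$, hence over $A_{n+1}$. Sections of smooth
affine schemes lift along henselian pairs (cf. \cite[Tag 07M7]{St}).
So $w_n$ extends to a lift $w_{n+1}$ of $x_{n+1}$. Since $W$ is
affine, the $w_n$ define a point of $W(\varprojlim A_n)$. Its image in
$X$ algebraizes $(x_n)$.
\end{proof}

\section{On the necessity of the assumptions}

\subsection{A curve with a loop}
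Let $k$ denote an algebraically closed field, and put
$f = v(v - u^2 + u) \in k[u,v]$. The curve $C = V(f)$ consists of two
copies of $\mathbb A^1$ that meet in two points $p$ and $q$. Let $A$
be the $f$-adic completion of $k[u,v]$, and put $I = fA$ and
$C_n = \Spec A/I^{n+1}$. The ring $A$ is Noetherian and regular of
dimension two. It is a domain, because $C$ is connected.

The open sets $U = C \setminus \{p\}$ and $V = C \setminus \{q\}$ are
connected and cover $C$, while $U \cap V$ has two components. Let $G$
be a group scheme over $k$ and $g \in G(k)$. The cocycle equal to $1$
on the first component and to $g$ on the second one defines compatible
$G$-torsors $T_n(g)$ on the schemes $C_n$.

\begin{lemma} \label{5.1}
Let $E$ be an abelian variety over $k$, and let $e \in E(k)$ be of
infinite order. Then $T_0(e)$ is not the restriction of an $E$-torsor
over $\Spec A$.
\end{lemma}

\begin{proof}
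Morphisms from $U$ or $V$ to $E$ are constant, since these are
connected reduced unions of rational curves. So $T_0(me)$ is trivial
only if $me = 0$. That is, the class of $T_0(e)$ in $H^1(C,E)$ has
infinite order.

On the other hand $H^1(\Spec A,E)$ is a torsion group (cf.
\cite[Chapter XIII]{Ra}). Indeed, a positive multiple of any class is
trivial over the fraction field of $A$, so the corresponding torsor
has a rational section. \'Etale locally this is a rational map from a
regular scheme of dimension at most two to $E$. It becomes a morphism
after blowing up closed points, and the exceptional projective lines
are contracted. So the rational section is defined everywhere.
\end{proof}

\subsection{Non-affine stabilizers}
The following result is the implication (iii) $\Rightarrow$ (i) of
Theorem \ref{1.1}. Since (ii) $\Rightarrow$ (iii) is trivial, it
completes the proof of that theorem.

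\begin{theorem} \label{5.2}
Let $X$ denote a quasi-separated algebraic stack with a non-affine
stabilizer. Then, for a suitable field $k$ and the above pair $(A,I)$,
the functor $X(A) \to \varprojlim X(A/I^n)$ is not essentially
surjective.
\end{theorem}

\begin{proof}
Choose $x \in X(k)$ such that $G = \Aut(x)$ is not affine. We may
assume that $k$ is algebraically closed and uncountable. As a
quasi-separated group algebraic space of finite type over a field, $G$
is a scheme. Its identity component $G^0$ has a non-zero abelian
variety $E$ as a quotient (cf. \cite[9.2, Theorem 1]{BLR}). Choose
$g \in G^0(k)$ whose image $e \in E(k)$ has infinite order.

Glue the constant points $x$ on the two open subschemes of $C_n$
defined by $U$ and $V$ by means of the cocycle $(1,g)$. This gives a
formal point $(x_n)$ with $\Isom(x,x_n) = T_n(g)$. Suppose that
$y \in X(A)$ algebraizes it, and put $Z = \Isom(x_A,y)$. Then $Z$ is
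of finite type over $A$, and $Z \times_A C_n \simeq T_n(g)$ is
faithfully flat over $C_n$ for all $n$.

By the local flatness criterion $Z$ is flat over $A$ at all points
above $C$. The flat locus is open in $Z$. Its image is an open subset
of $\Spec A$ that contains $C$, hence all closed points. So the flat
locus is an fppf covering of $\Spec A$. Since $G$ acts simply
transitively on the sections of $Z$, it follows that $Z$ is a
$G$-torsor.

The quotient $Z/G^0$ is finite \'etale over $A$. Because
$g \in G^0(k)$, the cocycle determines a section of it over $C$. This
section extends to $\Spec A$, as $(A,I)$ is a henselian pair. Its
preimage in $Z$ is a $G^0$-torsor. The induced $E$-torsor restricts to
$T_0(e)$, in contradiction to \ref{5.1}.
\end{proof}

\begin{remark} \label{5.3}
The existence of the charts in Theorem \ref{1.3} (a) implies condition
(iii) of Theorem \ref{1.1} by infinitesimal lifting. So it also
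characterizes the stacks with affine stabilizers among the
quasi-separated ones.
\end{remark}

\subsection{Quasi-separatedness}
The same curve shows that the standing assumption of Theorem
\ref{1.1} is needed.

\begin{example} \label{5.4}
Let $k$ be of characteristic zero, and let
$X = \mathbb A^1_k/\mathbb Z$ be the quotient by translations. It is
an algebraic space, so its stabilizers are trivial. It is not
quasi-separated.

The cocycle $(0,1)$ defines a non-trivial $\mathbb Z$-torsor on each
$C_n$. As $C_n$ is affine, the cocycle is the difference of a regular
function on $U$ and one on $V$. These functions can be chosen
compatibly in $n$, because $H^1(C,I^n/I^{n+1}) = 0$. They define a
formal point of $X$. An algebraization would extend the
$\mathbb Z$-torsor to $\Spec A$. But \'etale $\mathbb Z$-torsors over
a Noetherian normal scheme are trivial. So this formal point is not
algebraizable.
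\end{example}

\end{document}
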